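# Sticky Maps and the Power Law for Favard Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Favard length of the $\delta$-neighborhood of a self-similar set of similarity dimension one is at most a negative power of $\log(1/\delta)$, unless the set lies in a line. No arithmetic, product or separation condition is assumed, and rotations and unequal ratios are allowed. The same bound holds for every uniformly non-flat Ahlfors regular set of dimension one. Both results follow from a deterministic percolation estimate for sticky maps on trees all of whose vertices split.

## §0 Introduction

Let $E\subset\mathbb R^d$ be compact, $d\ge2$, and let $E(\delta)$ be its open $\delta$-neighborhood. The *Favard length* of $E(\delta)$ is
$$\operatorname{Fav}(E(\delta))=\int_{S^{d-1}}\big|\{\theta\cdot x:x\in E(\delta)\}\big|\,d\theta,$$
where $d\theta$ has total mass one. If $E$ is purely unrectifiable and has finite length, this tends to zero with $\delta$ by the Besicovitch–Federer theorem. The Favard length problem, also called Buffon's needle problem, asks for the rate.

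Write $N=\log(1/\delta)$. For planar sets of positive length, Mattila [M] showed that the decay is no faster than $1/N$. Peres and Solomyak [PS] gave the first quantitative upper bound for self-similar sets. Nazarov, Peres and Volberg [NPV] proved the power law $N^{-1/6+\epsilon}$ for the four-corner Cantor set. Power laws followed for product sets with a tiling property [LZ], for the Sierpiński gasket [BV1], and for sets generated by four homotheties of equal ratio [BLV]. Further classes of rational product sets are treated in [BLV], [LM] and [Ma].

These arguments depend on the zeros of a trigonometric polynomial attached to the set. For general planar sets generated by homotheties of equal ratio, the best bound I know of is $e^{-c\sqrt{\log N}}$, due to Bond and Volberg [BV2]. The question of a power law is discussed in [La]. For uniformly non-flat regular sets in the plane, Dąbrowski's work [D] gives a negative power of $\log\log N$.

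Call $E$ *regular* if $\mathcal H^1(E\cap B(x,r))$ is comparable to $r$ for $x\in E$ and $0<r\le\operatorname{diam}E$. Call it *uniformly non-flat* if, for some $\beta>0$, none of these sets $E\cap B(x,r)$ lies within $\beta r$ of a line. We will prove

**Theorem 0.1.** *Suppose that one of the following holds.*

*A: $E$ is the attractor of finitely many contracting similarities whose ratios have sum $1$, and $E$ is not contained in a line.*

*B: $E$ is regular and uniformly non-flat.*

*Then there are $C,c>0$ such that*
$$\operatorname{Fav}(E(\delta))\le C\big(\log(1/\delta)\big)^{-c},\qquad 0<\delta<1/2.$$

The exponent depends on $E$. It is not sharp, and for the special sets listed above it is smaller than the known ones.

Our tree terminology is adapted from the Kakeya constructions of Bateman [B] and Bateman and Katz [BK]. They compress a family of lines by a random sticky map on a tree. The relevant $L^2$ energy is a sum over splitting vertices, each generation of which adds a unit of resistance, and Lyons' percolation theorem [L] turns large resistance into small measure. Here the sticky map is prescribed and only the direction of projection is random. Our task is to show that splitting vertices still cost energy in most directions.

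## §½ Outline

In §1 we state the theorem for trees, together with its main step, Claim 1.2. The claim says that in all but a few directions, a definite proportion of the rays is projected with high multiplicity.

To prove it we study the exceptional directions. In such a direction the total energy is bounded, so a typical vertex contributes very little at the finest resolution. In §3 we show, using a Fourier estimate from §2, that the contribution is already small at a coarse resolution. Hence two nearby exceptional directions put the rays in almost the same order. In §4 we show that this forces a typical vertex to lie near a line, contradicting splitting. We then apply the claim repeatedly down the tree. Theorem 0.1 is deduced in §5.

Throughout, $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $d$ and on the constant $A$ defined below.

## §1 Splitting Vertices and Sticky Maps

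Fix $A\ge1$. A *tree* is a probability space $(X,\mu)$ with nested finite measurable partitions $\mathcal T_0=\{X\},\mathcal T_1,\mathcal T_2,\dots$ such that
$$A^{-1}2^{-j}\le \mu(P)/\mu(Q)\le A2^{-j}\qquad\text{whenever } Q\in\mathcal T_k,\ P\in\mathcal T_{k+j},\ P\subset Q.$$
Members of $\mathcal T_k$ are *vertices of height $k$*, and points of $X$ are *rays*.

A measurable map $\sigma:X\to\mathbb R^d$ is *sticky* if $\operatorname{diam}\sigma(Q)\le2^{-k}$ for every $Q\in\mathcal T_k$. The vertex $Q\in\mathcal T_k$ *splits* if for every line $\ell$,
$$\mu\{x\in Q:\operatorname{dist}(\sigma(x),\ell)\ge 2^{-k}/A\}\ge\mu(Q)/A.$$

**Theorem 1.1.** *Suppose that $\sigma$ is sticky and every vertex splits, and let $E=\sigma(X)$. There is $c=c(A,d)>0$ such that*
$$\operatorname{Fav}(E(2^{-N}))\lesssim N^{-c},\qquad N\ge1.$$

We assume these hypotheses through §4. We usually suppress $\sigma$, writing $\theta\cdot x$ and $|x-y|$ for $\theta\cdot\sigma(x)$ and $|\sigma(x)-\sigma(y)|$.

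For $P\in\mathcal T_j$ fix a point $z_P\in\sigma(P)$. The subtree rooted at $P$, with normalized measure and the map $2^j(\sigma-z_P)$, satisfies the same hypotheses. Let $\mu_P$ be the distribution of this map. It is a probability measure on the closed unit ball.

Given $\lambda\ge1$, an integer $n\ge1$ and $0<\varepsilon\le1$, define the set of *light rays*
$$G_\theta=\big\{x:\ \mu\{y:|\theta\cdot(x-y)|\le w\}\le\lambda w\ \text{ for all } w\ge2^{-n}\big\}$$
and the set of *exceptional directions*
$$S=\{\theta:\mu(X\setminus G_\theta)\le\varepsilon\}.$$

**Claim 1.2.** *There is $B=B(A,d)$ with the following property. For every power of two $\lambda\ge B$ there are powers of two $n\le\lambda^B$ and $\varepsilon\ge\lambda^{-B}$, depending only on $\lambda,A,d$, for which $|S|\le1/\lambda$.*

## §2 Sums of Independent Rays

The first lemma is a flattening estimate. Results of this kind are due to Tsujii [T], Rossi and Shmerkin [RS], and Khalil [Kh]. We give a direct proof of the version we need.

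We use two standard inequalities. If $V,V'$ are independent with distribution $\nu$, and $\widehat\nu(\xi)=\mathbb Ee^{-i\xi\cdot V}$, then
$$\sup_y\mathbb P(|V-y|\le1)\lesssim\int_{|\xi|\le1}|\widehat\nu|,\qquad \int_{|\xi|\le U}|\widehat\nu|^2\lesssim U^d\,\mathbb P(|V-V'|\le1/U).\tag{2.1}$$
Both follow by testing against a nonnegative function that is at least one on the unit ball and has Fourier support in that ball.

**Lemma 2.1.** *There is an integer $K=K(A,d)$ such that for independent rays $x_1,\dots,x_K$, all $z\in\mathbb R^d$ and all $0<s\le1$,*
$$\mathbb P\big(|\sigma(x_1)+\dots+\sigma(x_K)-z|\le s\big)\lesssim s^{3/2}.$$

*Proof.* Let $K=4^q$ with $2^q\ge2A$, and put $r_j=2^{-qj}$. Until $q$ is chosen, implied constants are independent of it. Let $\mathcal F_j$ record the vertices of height $qj$ containing the $x_i$. Put
$$Z=\sum_i\sigma(x_i)-z,\qquad Z_j=\mathbb E(Z\mid\mathcal F_j).$$
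Given $\mathcal F_j$, the vector $V=(Z_{j+1}-Z_j)/r_j$ is a sum of $K$ independent mean-zero vectors $Y_i$ with $|Y_i|\le1$. Each $Y_i$ is within $2^{-q}$ of a fixed translate of $\sigma(x_i)/r_j$. Splitting therefore gives $\mathbb E\operatorname{dist}(Y_i,\ell)^2\ge1/(4A^3)$ for every line $\ell$.

Divide the sum into two halves, and let $\Sigma$ be the covariance matrix of either half. Taking $\ell$ to be its top eigenline, we see that $\Sigma$ has two eigenvalues $\gtrsim K$. For $|\xi|\le1$, the inequality $\cos u\le1-u^2/4$ on $[-2,2]$ gives
$$|\mathbb Ee^{-i\xi\cdot Y_i}|^2\le\exp\big(-\tfrac12\mathbb E(\xi\cdot Y_i)^2\big).$$
By (2.1), each half lies in any given unit ball with probability $\lesssim1/K$. By Hoeffding's inequality, its norm is at least $u$ with probability $\lesssim e^{-2u/\sqrt K}$.

If $|V-y|\le1$, one of the halves has norm at least $(|y|-1)/2$. Conditioning on that half, we obtain
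$$\mathbb P(|V-y|\le1\mid\mathcal F_j)\lesssim K^{-1}e^{-|y|/\sqrt K}.$$
Now let $w_j=\exp(-|Z_j|/(\sqrt K r_j))$ and $y_0=-Z_j/r_j$. Since $\sqrt K r_{j+1}=r_j$, we have $w_{j+1}=e^{-|V-y_0|}$. Thus
$$\mathbb E(w_{j+1}\mid\mathcal F_j)\lesssim K^{-1}\int e^{-|y-y_0|}e^{-|y|/\sqrt K}\,dy\lesssim K^{-1}w_j.$$
Choose $q$ so large that the left side is at most $K^{-3/4}w_j$. Then $\mathbb Ew_j\le r_j^{3/2}$. If $|Z|\le r_j$, then $|Z_j|\le(K+1)r_j$, so $w_j\ge e^{-2\sqrt K}$. Markov's inequality finishes the proof. ∎

Set $\gamma=1/(8K)$ and $\alpha=\gamma/4$.

**Lemma 2.2.** *Suppose that $S\ne\emptyset$, that $1\le T=2^i\le1/\varepsilon$, and that $i+j\le n$. For $P\in\mathcal T_j$ put*
$$b_P(\theta)=\int_{\mathbb R}\min\Big(\frac{|t|}T,\frac T{|t|}\Big)^2|\widehat{\mu_P}(t\theta)|^4\,dt.$$
*Then*
$$\sum_{P\in\mathcal T_j}\mu(P)\int b_P\,d\theta\lesssim\lambda T^{-2\gamma}.$$

*Proof.* Choose a random ray $x$, and then a random ray $x'$ in the same vertex of height $j$. Using any one direction of $S$, we find for $1\le U\le T$ that
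$$\mathbb P(|x-x'|\le2^{-j}/U)\le\varepsilon+A\lambda/U\lesssim\lambda/U.$$
Hence (2.1) and Lemma 2.1 give, for every $U\ge1$,
$$\sum_P\mu(P)\int_{|\xi|\le U}|\widehat{\mu_P}|^2\lesssim\frac{\lambda U^d}{\min(U,T)},\qquad\int_{|\xi|\le U}|\widehat{\mu_P}|^{2K}\lesssim U^{d-3/2}.$$
For $0\le s\le1$ we have $s^4\le U^{-2\gamma}s^2+U^{1/4}s^{2K}$, as one sees by comparing $s$ with $U^{-\gamma}$. It follows that
$$U^{1-d}\sum_P\mu(P)\int_{|\xi|\le U}|\widehat{\mu_P}|^4\lesssim\lambda U^{-2\gamma}\max(1,U/T).$$
In polar coordinates, the range $U/2<|t|\le U$ contributes at most a constant times $\min(U/T,T/U)^2$ times this quantity. The range $|t|\le1$ contributes $O(T^{-2})$. Sum over dyadic $U$. ∎

## §3 Energy Estimates

As in [B, §3], we sort pairs of rays by the scale at which they separate. Fix smooth functions with
$$\mathbf 1_{[1/2,2]}\le\chi\le\mathbf 1_{[1/4,4]},\qquad \mathbf 1_{[-2,2]}\le\psi\le\mathbf 1_{[-3,3]},$$
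and write $\psi_m(u)=2^m\psi(2^mu)$. For $0\le k\le m\le n$ define
$$e_{k,m}(x,\theta)=\int\chi(2^k|x-y|)\,\psi_m(\theta\cdot(x-y))\,d\mu(y),\qquad a_{k,m}(\theta)=\int_{G_\theta}e_{k,m}(x,\theta)\,d\mu(x).$$
Thus $a_{k,m}$ is the energy produced at scale $2^{-k}$, measured at resolution $2^{-m}$. The definition of $G_\theta$ gives
$$\sum_{k\le m}a_{k,m}(\theta)\lesssim\lambda.\tag{3.1}$$
The next proposition says that on $S$ the resolution matters very little.

**Proposition 3.1.** *For $0\le k\le m<n$,*
$$\int_S|a_{k,m+1}-a_{k,m}|\,d\theta\lesssim\lambda^2\big(2^{-\alpha(m-k)}+\varepsilon^\alpha\big).$$

*Proof.* We may assume $S\neq\emptyset$, and by (3.1) also $m-k\ge20$. Let $T=2^i$ be the largest power of two with $T^4\le\min(2^{m-k},1/\varepsilon)$. It suffices to prove the bound $\lambda^2T^{-\gamma}$.

Put $j=m-i$ and $\eta=2^{k-j}$, so that $\eta\le\min(T^{-3},2^{-15})$. Partition the sphere into sets $I$ of diameter at most $\eta$ and measure comparable to $\eta^{d-1}$, and fix one of them. Call a pair $(P,P')$ of vertices of height $j$ *aligned* if:

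1. $P$ meets $G_\theta$ for some $\theta\in I$;
2. $2^{-k}/8\le|z_P-z_{P'}|\le8\cdot2^{-k}$;
3. $|\theta\cdot(z_P-z_{P'})|\le5\cdot2^{-j}$ for some $\theta\in I$.

For an aligned pair, $|\theta\cdot(z_P-z_{P'})|\le13\cdot2^{-j}$ for every $\theta\in I$.

Each vertex belongs to $O(\lambda)$ aligned pairs. Indeed, all partners of a given $P$ lie in a slab of width $O(2^{-j})$ about a light ray of $P$. All partners of a given $P'$ lie in such a slab about a light ray of any one of those partners. In both cases the slab has mass $O(\lambda2^{-j})$.

Let $\varphi=\psi_1-\psi_0$ and $\varphi_m(u)=2^m\varphi(2^mu)$. For $\theta\in S\cap I$ we have
$$a_{k,m+1}-a_{k,m}=\sum_{\text{aligned}}\int_{P\cap G_\theta}\int_{P'}\chi(2^k|x-y|)\,\varphi_m(\theta\cdot(x-y))\,d\mu(y)\,d\mu(x).$$
Replacing $P\cap G_\theta$ by $P$ changes the sum by $O(\varepsilon\lambda T)$. Replacing the cutoff by the constant $\chi(2^k|z_P-z_{P'}|)$ changes it by $O(\eta\lambda T)$. Both errors are $O(\lambda/T)$. Define
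$$g^{\theta}_{P,P'}(u)=\iint\varphi_i\big(u+\theta\cdot(v-v')\big)\,d\mu_P(v)\,d\mu_{P'}(v').$$
For $\theta,\theta'\in I$ we have $\|g^\theta_{P,P'}-g^{\theta'}_{P,P'}\|_\infty\lesssim T^2\eta\le1/T$. There are $O(\lambda2^j)$ aligned pairs. So for $\theta\in S\cap I$ and every $\theta'\in I$,
$$|a_{k,m+1}(\theta)-a_{k,m}(\theta)|\lesssim\frac\lambda T+2^{-j}\sum_{\text{aligned}}\Big|g^{\theta'}_{P,P'}\big(2^j\theta\cdot(z_P-z_{P'})\big)\Big|.\tag{3.2}$$

Now hold $\theta'$ fixed and let $\theta$ be uniform in $I$. The vector $z_P-z_{P'}$ is nearly orthogonal to the directions of $I$. Hence the function $2^j\theta\cdot(z_P-z_{P'})$ has spherical gradient comparable to $1/\eta$ on a cap of radius $\eta$ containing $I$, and its distribution has bounded density. The average of the corresponding term in (3.2) is therefore $\lesssim\|g^{\theta'}_{P,P'}\|_1$.

The function $g^{\theta'}_{P,P'}$ is supported in $[-5,5]$. Since $\varphi$ has mean zero, $|\widehat\varphi(t)|\lesssim\min(|t|,1/|t|)$. Plancherel's theorem gives
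$$\|g^{\theta'}_{P,P'}\|_1\lesssim\|g^{\theta'}_{P,P'}\|_2\lesssim b_P(\theta')^{1/2}+b_{P'}(\theta')^{1/2}.$$
Average over $\theta'\in I$, and sum over the aligned pairs and over $I$. By Cauchy–Schwarz and Lemma 2.2,
$$\int_S|a_{k,m+1}-a_{k,m}|\,d\theta\lesssim\frac\lambda T+\lambda\sum_{P\in\mathcal T_j}\mu(P)\int b_P^{1/2}\,d\theta\lesssim\lambda^2T^{-\gamma}.\qquad∎$$

**Corollary 3.2.** *Let $\varepsilon=n^{-2/\alpha}$. For $0\le p\le n$ put*
$$W_p=\frac1n\sum_{k=0}^{n-p}a_{k,k+p}.$$
*Then*
$$\int_SW_p\,d\theta\lesssim\lambda^2\big(2^{-\alpha p}+1/n\big).$$

*Proof.* We have $a_{k,k+p}\le a_{k,n}+\sum_{m=k+p}^{n-1}|a_{k,m+1}-a_{k,m}|$. Sum over $k$, and use (3.1), Proposition 3.1 and $n\varepsilon^\alpha=1/n$. ∎

## §4 The Geometric Argument and Percolation

Let $\lambda$ be a large power of two, and define
$$R=\lambda^{4/\alpha},\quad\tau=(R\lambda^{d+4})^{-1/\alpha},\quad\kappa=\tau\lambda^{-d},\quad L=\lambda^4\kappa^{-2},\quad n=\lambda^4L,\quad\varepsilon=n^{-2/\alpha}.$$
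Since $1/\alpha$ is an integer, all of these are fixed integer powers of $\lambda$. Write $R=2^{p_0}$ and $\tau=2^{-p_1}$.

To prove Claim 1.2, suppose for a contradiction that $|S|>1/\lambda$. By Corollary 3.2 and Markov's inequality, there is $S'\subset S$ with $|S'|\ge1/(2\lambda)$ on which
$$\sum_{p=p_0}^LW_p\lesssim\frac1\lambda,\qquad RW_{p_1}\lesssim\lambda^{-d-1}.\tag{4.1}$$

Some cap of diameter $\tau$ meets $S'$ in measure $\gtrsim\tau^{d-1}/\lambda$. The points of this cap within distance $s$ of a proper subspace have measure $\lesssim s\tau^{d-2}$. We can therefore choose $\theta_0,\dots,\theta_{d-1}\in S'$ in the cap, each at distance $\gtrsim\tau/\lambda$ from the span of its predecessors.

The matrix with rows $\theta_0$ and $(\theta_i-\theta_0)/\tau$, $1\le i<d$, has bounded entries, and its determinant has absolute value $\gtrsim\lambda^{1-d}$. Consequently
$$|v|\lesssim\lambda^{d-1}\tau^{-1}\max_i|\theta_i\cdot v|\qquad\text{for all }v\in\mathbb R^d.\tag{4.2}$$

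Put $G=\bigcap_iG_{\theta_i}$, so that $\mu(X\setminus G)\le d\varepsilon$. Choose $m$ uniformly from $\{0,\dots,n/2-1\}$, put $r=2^{-m}$, and independently choose a random ray $x$. Let $P\in\mathcal T_m$ be the vertex containing $x$, and let $Q$ be its ancestor of height $h=L\lfloor m/L\rfloor$. Finally choose $x'$ according to $\mu$ conditioned on $P$. Define
$$F_i(u)=\mu\{y\in G\cap Q:\theta_i\cdot y\le u\},\qquad\rho_i=\frac{F_i(\theta_i\cdot x+2r)-F_i(\theta_i\cdot x-2r)}{4r}.$$
Note that $\rho_i$ is determined by $m$ and $x$.

**Lemma 4.1.** *With probability $1-O(1/\lambda)$, the following hold for every $i$.*

*A: $x,x'\in G$ and $\rho_i\ge1/(8A)$.*

*B: $|F_i(\theta_i\cdot x')-F_i(\theta_i\cdot x)-\rho_i\theta_i\cdot(x'-x)|\le\kappa r$.*

*C: Every $y\in Q$ with $|\theta_i\cdot(y-x)|\le r$ satisfies $|y-x|\le Rr$.*

*D: For $z=x$ and $z=x'$,*
$$\Gamma(z):=\mu\{y:|y-z|\le2Rr,\ |\theta_0\cdot(y-z)|\le\tau|y-z|\}\le\kappa r.$$

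*Proof of A.* Outside an event of probability $O(\varepsilon)$, we have $x,x'\in G$ and $\mu(G\cap P)\ge\mu(P)/2$. Also $\rho_i\ge\mu(G\cap P)/(4r)$.

*Proof of B.* This is a standard quantitative differentiation argument. Fix $i$ and $Q$, write $F=F_i$ and $\nu=dF$, and put $\delta=2^{-n}$. By lightness, $\nu(J)\le\lambda|J|$ for intervals $J$ of length at least $\delta$. Define
$$D_r(u,u')=F(u')-F(u)-(u'-u)\frac{F(u+2r)-F(u-2r)}{4r}.$$
For $|s|\le2r$, the function $u\mapsto D_r(u,u+s)$ is the convolution of $\nu$ with a function of mean zero and total variation $O(1)$, supported in $[-2r,2r]$. The Fourier transform of that function is $\lesssim r\min(r|\xi|,1/(r|\xi|))$. Summing over dyadic $r\ge\delta$, we get
$$\sum_rr^{-3}\iint_{|u-u'|\le2r}D_r^2\,du\,du'\lesssim\int\frac{|\widehat\nu(\xi)|^2}{1+\delta^2\xi^2}\,d\xi\lesssim\lambda\mu(Q).\tag{4.3}$$
The last step uses that the convolution of $\nu$ with $\delta^{-1}e^{-|u|/\delta}$ is $O(\lambda)$.

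Given $m$, the pair $(x,x')$ satisfies $|x-x'|\le r$ and has density $O(1/r)$ with respect to $\mu\times\mu$. Moving $u$ and $u'$ by at most $\delta$ changes $D_r$ by $O(\lambda\delta)$ in this range. The measure $\nu\times\nu$ gives mass at most $\lambda^2\delta^2$ to each square of side $\delta$. Averaging over such squares and applying (4.3) to every $Q$ in each of the $n/(2L)$ blocks of heights, we obtain
$$\mathbb E\Big[\mathbf 1_{x,x'\in G}\;r^{-2}D_r(\theta_i\cdot x,\theta_i\cdot x')^2\Big]\lesssim\frac{\lambda^3}L+\lambda^22^{-n}\lesssim\frac{\kappa^2}\lambda.$$
Now apply Chebyshev's inequality.

*Proof of C.* Suppose that $y$ violates C. Choose $k$ with $2/3\le2^k|x-y|<4/3$. Since $Rr<|x-y|\le2^{-h}$, we have $k\ge h$ and $p_0\le m-k\le L$.

Every ray $y'$ in the vertex of height $m$ containing $y$ satisfies $2^k|x-y'|\in[1/2,2]$ and $|\theta_i\cdot(x-y')|\le2r$. Hence $e_{k,m}(x,\theta_i)\ge1/A$. The probability that $x\in G$ and C fails for $\theta_i$ is therefore $\lesssim\sum_{p=p_0}^LW_p(\theta_i)$. This is $\lesssim1/\lambda$ by (4.1).

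*Proof of D.* Since $(m,x)$ and $(m,x')$ have the same distribution, it is enough to treat $z=x\in G$. For $0\le k\le n-p_1$, the rays with $2^{-k-1}<|y-x|\le2^{-k}$ contribute at most $\tau2^{-k}e_{k,k+p_1}(x,\theta_0)$ to $\Gamma(x)$. They contribute nothing unless $m\le k+p_0+1$. The remaining rays counted by $\Gamma(x)$ satisfy $|\theta_0\cdot(y-x)|\le2^{-n}$, so they contribute at most $\lambda2^{-n}$. Summing first over $m$ and using (4.1), we find
$$\mathbb E\big[\mathbf 1_{x\in G}\,\Gamma(x)/r\big]\lesssim\tau RW_{p_1}(\theta_0)+\lambda2^{-n/2}\lesssim\kappa/\lambda.$$
Markov's inequality completes the proof of the lemma. ∎

*Proof of Claim 1.2.* Work on the event of Lemma 4.1. Put
$$H_i(y)=\mathbf 1_{\theta_i\cdot(y-x')\le0}-\mathbf 1_{\theta_i\cdot(y-x)\le0},$$
so that
$$F_i(\theta_i\cdot x')-F_i(\theta_i\cdot x)=\int_{G\cap Q}H_i\,d\mu.$$
Suppose that $y\in Q$ and $H_i(y)\ne H_0(y)$. One of the two values is nonzero, so C gives $|y-x|\le Rr$, and hence $|y-x'|\le2Rr$. Moreover, for $z=x$ or $z=x'$, exactly one of $\theta_0\cdot(y-z)$ and $\theta_i\cdot(y-z)$ is positive. This implies $|\theta_0\cdot(y-z)|\le\tau|y-z|$. By D, the set of such $y$ has mass at most $2\kappa r$.

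Together with B, this shows that $v=\sigma(x')-\sigma(x)$ satisfies
$$|\rho_i\theta_i\cdot v-\rho_0\theta_0\cdot v|\lesssim\kappa r\qquad\text{for every }i.$$
Let $w$ be the vector with $\rho_i\theta_i\cdot w=1$ for every $i$. It depends only on $m$ and $x$. By A and (4.2),
$$\big|v-(\rho_0\theta_0\cdot v)\,w\big|\lesssim\lambda^{d-1}\tau^{-1}\kappa r=r/\lambda.$$

Thus, with probability $1-O(1/\lambda)$, the point $\sigma(x')$ is within $O(r/\lambda)$ of a line determined by $m$ and $x$. But $P$ splits. So, conditionally on $m$ and $x$, the distance from $\sigma(x')$ to any given line is at least $r/A$ with probability at least $1/A$. For large $\lambda$ this is a contradiction. ∎

It remains to percolate. Removing regions of high multiplicity by the maximal theorem is also a step in [PS] and [NPV].

*Proof of Theorem 1.1.* We may assume that $N$ is large. Let $\lambda$ be the largest power of two with $\lambda^{2B+1}\le N$. Take $n,\varepsilon$ from Claim 1.2, and put $J=\lambda/\varepsilon$, so that $Jn\le N$. Write $G_\theta(Q)$ and $S(Q)$ for the light rays and exceptional directions of the rescaled subtree rooted at $Q$.

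Fix $\theta$ and declare the root alive. If $Q\in\mathcal T_{ln}$ is alive and $l<J$, remove each descendant $P\in\mathcal T_{(l+1)n}$ with $\mu(P\setminus G_\theta(Q))>0$. Declare its other descendants of that height alive.

Let $u_l$ be the mass alive at height $ln$, averaged over $\theta$. A living vertex $Q$ loses more than $\varepsilon\mu(Q)$ unless $\theta\in S(Q)$, and $|S(Q)|\le1/\lambda$. Therefore
$$u_{l+1}\le u_l-\varepsilon(u_l-1/\lambda),$$
which gives $u_J\le1/\lambda+(1-\varepsilon)^J\lesssim1/\lambda$.

If $P$ is alive at height $Jn$, the $2^{-N}$-neighborhood of $\sigma(P)$ has projection of length $\lesssim\mu(P)$. So the surviving vertices contribute $O(u_J)$ to the Favard length.

If $P\in\mathcal T_{(l+1)n}$ was removed, there are $x\in P$ and $w\ge2^{-(l+1)n}$ with
$$\mu\{y:|\theta\cdot(y-x)|\le w\}>\lambda w/A.$$
The $2^{-N}$-neighborhood of $\sigma(P)$ projects into $[\theta\cdot x-2w,\theta\cdot x+2w]$. On this interval, the Hardy–Littlewood maximal function of the projected measure is $\gtrsim\lambda$. By the weak $(1,1)$ inequality, all the removed vertices together contribute length $O(1/\lambda)$ for each $\theta$. Hence
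$$\operatorname{Fav}(E(2^{-N}))\lesssim1/\lambda\lesssim N^{-1/(2B+1)}.\qquad∎$$

**Remark 4.2.** Let $d=2$, and consider the lines $y=a+bt$ with $(a,b)\in E(2^{-N})$. Each vertical slice of their union is a dilate of a projection of $E(2^{-N})$. So the union has area $O(N^{-c})$ over $0\le t\le2$. This is a deterministic counterpart of [B, Claim 3.1 B]. The exponent is smaller, but the estimate holds for every sticky map whose vertices all split.

## §5 The Self-Similar and Regular Cases

We finish by building a tree for each class of sets in Theorem 0.1.

*Proof of Theorem 0.1 part A.* Let the similarities have ratios $r_1,\dots,r_M$, and normalize $\operatorname{diam}E=1$. Give $X=\{1,\dots,M\}^{\mathbb N}$ the product measure with weights $r_i$, and let $\sigma$ be the coding map onto $E$. Let $\mathcal T_k$ consist of the cylinders at which the product of the ratios first becomes at most $2^{-k}$. The mass of such a cylinder equals the diameter of its image, and lies between $2^{-k}\min_ir_i$ and $2^{-k}$. Thus we have a tree, and $\sigma$ is sticky.

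Choose three non-collinear points of $E$. There is $s>0$ such that every line is at distance at least $2s$ from one of them. The ball of radius $s$ about each of the three has preimage of positive measure. So the root splits if $A$ is large. Every vertex is a similar copy of the root, so every vertex splits after one further increase of $A$. Theorem 1.1 applies. ∎

*Proof of Theorem 0.1 part B.* Let $\mu$ be normalized length on $E$. By Christ's construction of dyadic cubes [Ch, Theorem 11], there are $c_1,C_1>0$, $t\in(0,1)$, and nested finite partitions of a subset $X\subset E$ of full measure with the following property. Each member of the $k$th partition has diameter at most $C_1t^k$ and contains $X\cap B(z,c_1t^k)$ for some $z\in E$. Skipping or repeating generations, we may take $t=1/2$ and $\mathcal T_0=\{X\}$. Regularity makes this a tree, and a small multiple of the identity is sticky.

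Let $Q\in\mathcal T_k$ contain $X\cap B(z,2s)$, where $s$ is comparable to $2^{-k}$ and $s\le\operatorname{diam}E$. Given a line $\ell$, non-flatness provides $y\in E\cap B(z,s)$ with $\operatorname{dist}(y,\ell)\ge\beta s$. We may assume $\beta\le1$. Then $X\cap B(y,\beta s/2)$ lies in $Q$, has mass comparable to $\mu(Q)$, and stays at distance at least $\beta s/2$ from $\ell$. So every vertex splits, for a suitable $A$. Since $X$ is dense in $E$, the two sets have the same open neighborhoods, and Theorem 1.1 applies. ∎
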